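# Computing the real dimension with a linear exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** The dimension of a semialgebraic subset of $\mathbb R^n$, described by $s$ polynomials of degree at most $d$, is usually computed by projecting the set. This takes $(sd)^{O(n^2)}$ operations in the worst case, although emptiness can be decided with $(sd)^{O(n)}$. We close this gap by a deterministic algorithm that computes the dimension, and the local dimension at a given point, with $(sd)^{O(n)}$ operations. No smoothness, compactness or genericity is assumed. The algorithm scans the sublevel sets of one polynomial and detects a fundamental class through the action of complex conjugation on Lefschetz thimbles. We also show that a $k$-dimensional set with integer coefficients of bit size $\tau$ has $k$-dimensional measure at least $2^{-\tau(sd)^{O(n)}}$.

## 1. Introduction

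The dimension of a semialgebraic set $S\subset\mathbb R^n$ is the largest $k$ for which some projection of $S$ to $k$ coordinates has an interior point. Together with quantifier elimination, this description gives an algorithm. If $S$ is defined by $s$ polynomials of degree at most $d$ and $0<k<n$, its cost is $(sd)^{O(k(n-k))}$; see Vorobjov [25], Koiran [18] and Basu, Pollack and Roy [6]. The exponent is thus quadratic in $n$ for sets of intermediate dimension.

In contrast, emptiness of $S$ can be decided with $(sd)^{O(n)}$ operations [5], and a linear exponent also suffices for the dimension of a complex variety [11]. Whether it suffices for the real dimension is a long-standing question; see the discussions in [3, 17, 20].

Several other methods have been developed. Vorobjov [25] obtains a linear exponent when the singular strata have bounded codimension in the set. Bannwarth and Safey El Din [3] replace quantifier elimination by polar varieties, Lairez and Safey El Din [20] recurse on fibers, and Harris, Hauenstein and Szanto [17] compute smooth points. To our knowledge, the best published worst-case exponent for arbitrary sets is still quadratic.

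We avoid projections and recursion altogether. A compact real algebraic set has a fundamental class modulo two [7, 23], so its dimension is the top degree of its homology. This does not by itself give a fast algorithm. The method of [4] is singly exponential only in a fixed number of degrees, and that of [10] requires well-conditioned input, whereas the dimension is hard to find only for degenerate input.

We therefore replace the set by a part of a sublevel set of a polynomial $f$, and raise the level from $-\infty$. At each critical point, a homology class is either created or destroyed. The Morse index gives the degree of this class, so it only remains to decide which event occurs. Smith theory reads this off from the complex critical points of $f$. The required complex data can be carried over from an explicit polynomial along a single path.

Our first main result, Theorem 5.1, computes the global and local dimensions of an arbitrary semialgebraic set with $(sd)^{O(n)}$ operations, and with $\tau^{O(1)}(sd)^{O(n)}$ bit operations for integer input. Our second, Theorem 5.3, gives lower bounds with the same linear exponent for the measure of the set and for the radius at which its local dimension is attained.

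The topological ingredients are classical. Vanishing cycles of real polynomials were studied by A'Campo [1] and Gusein-Zade [16], and Vassiliev [24] follows them combinatorially through bifurcations. Our initial intersection matrix is a case of Gabrielov's formula [15]. Picard–Lefschetz theory is used in [19] to compute the homology of complex hypersurfaces, and updating Betti numbers one cell at a time goes back to [12]. What we add is a reduction of the dimension problem to these tools whose total size is $(sd)^{O(n)}$.

Section 2 collects the topological facts and presents the scan. Section 3 computes its input, and Section 4 chooses the polynomial to be scanned. The main results are in Section 5, and the proofs are in Section 6.

## 2. Preliminaries: Fundamental classes, thimbles and a generic algorithm

Homology has coefficients in $\mathbb F_2$, and $b_j:=\dim H_j$. We put $\dim\varnothing:=-1$ and assume $s,n\ge1$ and $d\ge2$. The local dimension $\dim_xS$ is the common dimension of the intersections of $S$ with all sufficiently small open balls $B(x,r)$.

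An *operation* is an arithmetic operation or a sign test in the ordered field generated by the input. A computation has *cost* $T$ if it uses at most $T$ operations and, on rational input of bit size $\tau$, at most $(\tau T)^{O(1)}$ bit operations. We use two standard deterministic subroutines.

- **(S1)** The sign vectors taken on $\mathbb R^n$ by $s$ polynomials of degree at most $d$ can be listed at cost $(sd)^{O(n)}$; see [5], Theorem 13.22.
- **(S2)** Suppose the number of variables is bounded by an absolute constant. Then quantifiers can be eliminated, and the connected components of a semialgebraic set can be described, at a cost polynomial in the size of the formula and the degrees; see [5, 22]. This includes comparing real roots and finding the signs of polynomials at them.

### 2.1. Dimension and homology

Sullivan [23] showed that the link of every point of a real algebraic set has even Euler characteristic. We need the following consequence.

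**Lemma 2.1.** *Let $Z$ be a nonempty, compact and relatively open subset of a real algebraic set. Then $\dim Z=\max\{j:b_j(Z)>0\}$.*

### 2.2. Critical values and thimbles

As is usual in the critical point method [5], we work with polynomials dominated by even powers of the variables.

**Assumption F.** We have $m\ge2$, an even $D\ge4$ and a polynomial
$$f=a_1z_1^D+\dots+a_mz_m^D+(\text{terms of degree less than }D)$$
with complex coefficients, where $a_1,\dots,a_m>0$. We write $\mu:=(D-1)^m$.

Such an $f$ has $\mu$ complex critical points, counted with multiplicity. Let $\chi_f(w)$ be the product of $w-f(z)$ over these points. We call $f$ *simple* if $\chi_f$ has $\mu$ distinct roots $w_1,\dots,w_\mu$. In this case all critical points are nondegenerate. If $f$ is also real, then a critical point is real exactly when its value is.

**Lemma 2.2.** *Let Assumption F hold with real coefficients.*

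(i) *Suppose the lower coefficients of $f$ are polynomials of degree at most three in at most three parameters. Then $\chi_f$ and its discriminant have degree $D^{O(m)}$ in the parameters and can be computed at cost $D^{O(m)}$. For rational input of bit size $\tau$, their coefficients have bit size $\tau D^{O(m)}$.*

(ii) *Suppose $f$ is simple. At cost $D^{O(m)}$ we can find, for every real critical value, the Morse index of its critical point and the sign at that point of a given polynomial of degree less than $D$.*

For a simple $f$, put $X_a:=\{z\in\mathbb C^m:\operatorname{Re}f(z)\le a\}$. Fix $a_0<\min_i\operatorname{Re}w_i$, and let
$$L:=H_m(\mathbb C^m,X_{a_0}).$$
Consider a simple path in $\{\operatorname{Re}w\ge a_0\}$ from $w_i$ to the boundary line, avoiding the other critical values. The fibers of $f$ over this path contain a family of $(m-1)$-spheres that shrink to the critical point. Their union is the *thimble* of the path, which we regard as an element of $L$.

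The set $X_{a_0}$ retracts onto the fiber $f^{-1}(a_0)$, and the boundary map identifies $L$ with $H_{m-1}(f^{-1}(a_0))$. The intersection form of the fiber therefore defines a bilinear form $\langle\cdot,\cdot\rangle$ on $L$.

In a compact smooth family with fixed $a_1,\dots,a_m$, the gradient has norm at least a constant times $|z|^{D-1}$ for large $|z|$. The derivative in the parameter is $O(|z|^{D-1})$. The usual lifts of vector fields along $\overline{\nabla f}$ are thus bounded near infinity, and the fibers form a locally trivial family away from the critical values. Hence the following classical facts apply; see [2], Chapters 1 and 2, and, for polynomials, [9, 21].

**Theorem 2.3 (Picard–Lefschetz).** *Let $f$ be simple.*

(i) *Let $a\in(a_0,\infty]$ differ from all $\operatorname{Re}w_i$. Then $H_j(X_a,X_{a_0})=0$ for $j\ne m$. For $j=m$, a basis is given by the thimbles of disjoint paths in $\{\operatorname{Re}w<a\}$, one for each critical value in that region.*

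(ii) *The form is symmetric, and $\langle T,T\rangle=0$ for every thimble $T$. The loop that follows the path of $T$, circles its critical value once in either direction and returns has monodromy $V\mapsto V+\langle V,T\rangle T$.*

(iii) *Consider a smooth path of simple polynomials with fixed $a_1,\dots,a_m$ and a common $a_0$. Parallel transport identifies the spaces $L$. It preserves the form and the thimbles of continuously varying paths.*

### 2.3. Encoding paths by orders

To compute with thimbles, we describe their paths by finite data.

**Definition 2.4.** A total order $\prec$ on $\{1,\dots,\mu\}$ is *admissible* if $i\prec j$ whenever $\operatorname{Re}w_i=\operatorname{Re}w_j$ and $\operatorname{Im}w_i<\operatorname{Im}w_j$. A *path system* for $\prec$ consists of the graphs of smooth functions $y_i:[a_0,\operatorname{Re}w_i]\to\mathbb R$ such that the $i$th graph ends at $w_i$, and $y_i<y_j$ on their common domain whenever $i\prec j$.

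**Lemma 2.5.** *Let $f$ be simple.*

(i) *Every admissible order has a path system. Its thimbles $T_1^\prec,\dots,T_\mu^\prec$ depend only on the order.*

(ii) *Let two admissible orders differ by exchanging consecutive elements $i,j$, where $\operatorname{Re}w_j<\operatorname{Re}w_i$. Passing from one to the other changes only the $i$th thimble, by*
$$T_i\longmapsto T_i+\langle T_i,T_j\rangle T_j.\tag{2.1}$$

(iii) *If $\prec$ remains admissible along a path as in Theorem 2.3(iii), then all $T_i^\prec$ remain constant.*

Admissible orders are the linear extensions of a partial order. Any two are therefore joined, through admissible orders, by at most $\mu^2$ exchanges of consecutive elements. Applying (2.1) at each exchange will be called *reordering*. It only requires comparisons of the $\operatorname{Re}w_i$ and linear algebra over $\mathbb F_2$.

### 2.4. A generic algorithm and its analysis

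Now let $f$ be real and simple, and write $M_a:=\{z\in\mathbb R^m:f(z)\le a\}$. Define $\bar\imath$ by $w_{\bar\imath}=\overline{w_i}$. Every admissible order $\prec$ has an admissible *mirror order* $\prec'$, in which $\bar\jmath\prec'\bar\imath$ if and only if $i\prec j$. We put
$$V_i:=T_i^\prec+T_{\bar\imath}^{\prec'}.\tag{2.2}$$
These vectors determine the total Betti number of the real sublevel sets.

**Theorem 2.6.** *Let $a>a_0$ differ from all $\operatorname{Re}w_i$, and put $I_a:=\{i:\operatorname{Re}w_i<a\}$. Then*
$$\sum_j b_j(M_a)=|I_a|-2\operatorname{rank}\{V_i:i\in I_a\}.\tag{2.3}$$

At a single level, (2.3) distinguishes neither the degrees nor the components. Comparing neighboring levels recovers both.

> **Algorithm 1** (Top homological degree by a level scan)
>
> **Require:** A real simple $f$ with $\chi_f(0)\ne0$, and a union $Y$ of components of $M_0$. The form $\langle\cdot,\cdot\rangle$ and the thimbles of an admissible order, in some basis of $L$.
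>
> 1. Reorder to the mirror order and form the vectors (2.2).
> 2. Set $B_0,\dots,B_m\leftarrow0$.
> 3. For each critical point $z\in Y$, by increasing value $v=f(z)$, let $j$ be its Morse index and let $e$ be the jump of the right-hand side of (2.3) at $a=v$. If $e=1$, increase $B_j$ by one. Otherwise decrease $B_{j-1}$ by one.
> 4. **Return** the largest $j$ with $B_j>0$, or $-1$ if there is none.

**Theorem 2.7.** *Algorithm 1 returns $\max\{j:b_j(Y)>0\}$, or $-1$ if $Y$ is empty.*

## 3. Computing the thimbles by deformation

In this section we provide the input of Algorithm 1. We start from a polynomial whose intersection form is explicit. For an integer $\kappa\ge2$, let
$$u(x):=\int_0^x\prod_{i=1}^{D-1}(y-\kappa^i)\,dy,\qquad h_0(z):=\sum_{\nu=1}^m\kappa^{\nu D^2}u(z_\nu).\tag{3.1}$$
The critical points of $h_0$ are $(\kappa^{\alpha_1},\dots,\kappa^{\alpha_m})$ for $\alpha\in\{1,\dots,D-1\}^m$. Let $C$ be the $(D-1)\times(D-1)$ matrix over $\mathbb F_2$ in which $C_{ij}=1$ exactly when $i=j$, or when $i$ is even and $|i-j|=1$.

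**Lemma 3.1.** *An integer $\kappa\le D^{O(m)}$ for which $h_0$ is simple can be found at cost $D^{O(m)}$. If $\prec$ orders the critical values by size, then the matrix $(\langle T_\alpha^\prec,T_\beta^\prec\rangle)$ equals $C^{\otimes m}+(C^{\otimes m})^{\mathsf T}$.*

We now join $h_0$ to the given polynomial. Only the motion of the critical values matters. It takes place in the plane, whatever the value of $m$, so that (S2) applies.

**Theorem 3.2.** *Let $f$ be real and simple with $\deg(f-h_0)<D$. Then the form and the thimbles of an admissible order of $f$ can be computed, in a basis of $L$, at cost $D^{O(m)}$.*

## 4. Input-dependent parameter selection

We next construct $f$ from a semialgebraic set. It will suffice to treat the following sets.

**Assumption B.** For $\varepsilon\in(0,1]$ we have
$$U_\varepsilon=\{x\in\mathbb R^n:g_0(x)>0,\dots,g_l(x)>0\},\qquad S_\varepsilon=U_\varepsilon\cap\{q=0\}.$$
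Here $q$ is a sum of squares, and $g_0$ is either $4-|x|^2$ or $\varepsilon-|x|^2$. The other polynomials do not depend on $\varepsilon$.

The first choice of $g_0$ serves for the global dimension and the second for the local one. Put $g:=g_0\cdots g_l$ and $m:=n+1$. For $\delta>0$, define
$$P(x,y):=q(x)+\bigl(y^2-g(x)+\delta\bigr)^2,\qquad Z_{\varepsilon,\delta}:=\{P=0\}\cap(U_\varepsilon\times\mathbb R).$$
This set consists of two copies of $S_\varepsilon\cap\{g\ge\delta\}$, glued along $\{g=\delta\}$. The doubling makes Lemma 2.1 applicable.

Let $D\ge4$ be the least even integer exceeding the degree of $P$ in $(x,y)$. From the coefficients of $g$, compute a $G\ge1$ with $|g(x)|\le G$ for all $|x|\le2$ and $\varepsilon\le1$. Subtract from $h_0$ a constant, again obtained from the coefficients, such that the resulting $h$ has only negative critical values and satisfies
$$h\le-1\quad\text{on }Q:=[-G-3,G+3]^m.$$
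Let $-A$ be the least critical value of $h$, which is its minimum on $\mathbb R^m$. For $\gamma>0$, put
$$f:=h+P/\gamma,\qquad Y_{\varepsilon,\delta,\gamma}:=\{f\le0\}\cap(U_\varepsilon\times\mathbb R).\tag{4.1}$$

The three parameters must be small, each relative to the previous one. A single polynomial tells us how small. With $\chi:=\chi_{h+tP}$, consider $\chi(0)\operatorname{disc}\chi$ as a polynomial in $(\varepsilon,\delta,t)$. It is a nonzero constant at $t=0$. Substitute $t=1/\gamma$, clear the denominator and multiply by $\delta^2-A\gamma$. This gives a nonzero polynomial $\Theta(\varepsilon,\delta,\gamma)$.

Let $K:=1+\deg\Theta$. Let $\varepsilon_0$ be the least absolute value of a nonzero coefficient of $\Theta$, divided by twice the sum of the absolute values of all coefficients. Finally, put
$$\Omega:=\{(\varepsilon,\delta,\gamma):0<\varepsilon\le\varepsilon_0,\ 0<\delta\le\varepsilon^K,\ 0<\gamma\le\delta^K\}.$$

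**Theorem 4.1.** *Under Assumption B, the following statements hold at every point of $\Omega$.*

(i) *The polynomial $f$ is simple, $\chi_f(0)\neq0$, and $Y_{\varepsilon,\delta,\gamma}$ is a union of components of $\{f\le0\}$.*

(ii) *The inclusion $Z_{\varepsilon,\delta}\subset Y_{\varepsilon,\delta,\gamma}$ is a homotopy equivalence.*

(iii) *With $\max\varnothing:=-1$, we have*
$$\dim S_\varepsilon=\dim Z_{\varepsilon,\delta}=\max\{j:b_j(Y_{\varepsilon,\delta,\gamma})>0\},$$
*and this number is constant on $\Omega$.*

One run of Algorithm 1, at the point $(\varepsilon_0,\varepsilon_0^K,\varepsilon_0^{K^2})$, therefore suffices.

## 5. Complexity and gap bounds

Let $p_1,\dots,p_s$ be real polynomials of degree at most $d$ in $n$ variables. Let $S$ be the set of points whose sign vector satisfies a given Boolean condition $\Phi$.

**Theorem 5.1.** *There is a deterministic algorithm that computes $\dim S$, and $\dim_xS$ for a given point $x$, with $(sd)^{O(n)}$ operations and evaluations of $\Phi$. If the coefficients and the coordinates of $x$ are rational of bit size at most $\tau$, it uses $\tau^{O(1)}(sd)^{O(n)}$ bit operations besides these evaluations. For $S=\{p_1=\dots=p_s=0\}$, it needs only $s\,d^{O(n)}$ operations. The bounds on the number of operations hold over every real closed field.*

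Unless the exponential time hypothesis fails, the exponent cannot be made $o(n)$. Indeed, a 3-CNF formula in $n$ variables translates into cubic equations whose solution set has dimension $0$ or $-1$, according to whether the formula is satisfiable.

The degrees of freedom of a mechanism are a standard example of a real dimension. Since bars impose quadratic equations, the case $d=2$ gives the following.

**Corollary 5.2.** *For a bar linkage with $N$ joints in the plane or in space, the dimension of the configuration space and its local dimension at a given configuration can be computed at cost $2^{O(N)}$.*

The construction also shows that a set cannot owe its dimension to an extremely small piece. We write $\mathcal H^k$ for the $k$-dimensional Hausdorff measure.

**Theorem 5.3.** *Let the coefficients be integers of bit size at most $\tau$. There is a number $\rho\ge2^{-\tau(sd)^{O(n)}}$, depending only on $s,d,n,\tau$, with the following properties.*

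(i) *If $x$ has rational coordinates of bit size at most $\tau$, then $\dim(S\cap B(x,\rho))=\dim_xS$.*

(ii) *If $k:=\dim S\ge1$, then $\mathcal H^k(S)\ge\rho$.*

The form of this bound cannot be improved. The conditions $2^\tau x_1=1$, $x_{i+1}=x_i^d$ for $i\le n-2$, and $0<x_n<x_{n-1}$ define a segment of length $2^{-\tau d^{n-2}}$.

We have not optimized the constants in the exponents. Our results concern quantifier-free descriptions. They do not give the dimension of a projection of $S$, since a projection may annihilate the fundamental class.

## 6. Proofs

**Proof of Lemma 2.1.** The set $Z$ is a union of components of the algebraic set and is thus semialgebraic. Triangulate it, and let $k:=\dim Z$. Homology vanishes above degree $k$, and the case $k=0$ is clear.

Let $k\ge1$, and consider a $(k-1)$-simplex that is a face of $\nu\ge1$ simplices of dimension $k$. The link of one of its interior points is the join of $\mathbb S^{k-2}$ with $\nu$ points. Its Euler characteristic is $1+(-1)^{k-1}(\nu-1)$. As $Z$ is relatively open, Sullivan's theorem applies and shows that $\nu$ is even. The sum of all $k$-simplices is therefore a nonzero cycle. It is not a boundary, because there are no $(k+1)$-simplices. ∎

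**Proof of Lemma 2.2.** (i) The leading monomials $z_\nu^{D-1}$ of the partial derivatives are pairwise coprime, so these derivatives form a Gröbner basis. The algebra $\mathcal A:=\mathbb C[z]/(\partial_1f,\dots,\partial_mf)$ thus has as a basis the $\mu$ monomials with all exponents at most $D-2$. By Stickelberger's theorem ([5], Chapter 4), $\chi_f$ is the characteristic polynomial of multiplication by $f$ on $\mathcal A$.

To find the matrix of this map, we reduce all monomials of degree at most $(m+1)D$, by increasing degree. Their number is
$$\binom{(m+1)D+m}{m}\le\bigl(e(2D+1)\bigr)^m.$$
Using $\partial_\nu f/(Da_\nu)$, a monomial divisible by $z_\nu^{D-1}$ is replaced by a combination of monomials of smaller degree. The recursion has depth at most $(m+1)D$. The entries of the matrix therefore have degree $O(mD)$ in the parameters and bit size $\tau D^{O(m)}$. Both $\chi_f$ and its discriminant are determinants of size at most $2\mu$, with polynomial entries in a bounded number of variables. This gives the asserted bounds.

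(ii) Here $\mathcal A\cong\mathbb C^\mu$, and $f$ separates the critical points. Hence $1,f,\dots,f^{\mu-1}$ is a basis of $\mathcal A$. Linear algebra yields real univariate polynomials $R_\nu$ with $z_\nu=R_\nu(f)$ in $\mathcal A$, so the critical point of value $w$ is $(R_1(w),\dots,R_m(w))$. Substitute this into the given polynomial and into the Hessian. By (S2) we obtain, at each real root of $\chi_f$, the desired sign and the signs of the coefficients of the characteristic polynomial of the Hessian. The latter has only real roots, so Descartes' rule gives the index. ∎

**Proof of Lemma 2.5.** (i) Draw the graphs in increasing order. Each must run above the earlier graphs and below the later critical values whose real parts lie in its domain. These requirements are compatible, since the earlier graphs already run below all later critical values. Admissibility makes them compatible with the prescribed endpoint.

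A convex combination of two path systems for $\prec$ is again such a system. Corresponding paths are therefore homotopic without meeting other critical values, and their thimbles agree.

(ii) Over $[a_0,\operatorname{Re}w_j]$, no graph lies between the $i$th and the $j$th. No critical value lies between them either, since each is the end of its own graph. We obtain a system for the new order by leading the $i$th path around $w_j$ and then along the other side of the $j$th path. Up to homotopy, this composes the old path with the loop associated with $T_j$. Theorem 2.3(ii) gives (2.1).

(iii) Fix a path system at one parameter value. The nearby motion of the critical values extends to an isotopy of the plane that is $C^1$-close to the identity and fixes $\{\operatorname{Re}w\le a_0\}$. It carries the system to path systems for the same order. By (i) and Theorem 2.3(iii), the thimbles are locally constant. ∎

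**Proof of Theorem 2.6.** Complex conjugation $c$ defines an action of $\Gamma:=\mathbb Z/2$ on the pair $(X_a,X_{a_0})$. The minimum of $f$ on $\mathbb R^m$ is a critical value, so the fixed pair is $(M_a,\varnothing)$. By Theorem 2.3(i), the homology of $(X_a,X_{a_0})$ is concentrated in degree $m$, where it is the subspace $L_a\subset L$ with basis $T_i^\prec$, $i\in I_a$.

We compute the Borel cohomology $H^N_\Gamma(X_a,X_{a_0})$ for $N>2m$ in two ways. Above the dimension of the space, restriction to the fixed pair is an isomorphism; see [8], Section VII.1. Since $\Gamma$ acts trivially on $M_a$, this gives
$$\dim H^N_\Gamma(X_a,X_{a_0})=\sum_jb_j(M_a).$$
On the other hand, the spectral sequence of the Borel fibration has a single nonzero row. Hence the same group is
$$H^{N-m}(\Gamma;L_a^*)=\ker(1+c^*)/\operatorname{im}(1+c^*),$$
whose dimension is $\dim L_a-2\operatorname{rank}\bigl((1+c)|_{L_a}\bigr)$.

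Finally, conjugation turns a path system for $\prec$ into one for $\prec'$. As $f$ is real, we obtain $cT_i^\prec=T_{\bar\imath}^{\prec'}$, that is, $(1+c)T_i^\prec=V_i$. ∎

**Proof of Theorem 2.7.** On $\mathbb R^m$, the function $f$ is proper, bounded below and Morse, with distinct critical values. When $a<0$ passes the value of a critical point $z$ of index $j$, one $j$-cell is attached to $M_a$ up to homotopy. Either $b_j$ increases by one, or $b_{j-1}$ decreases by one. By Theorem 2.6, these cases correspond to $e=1$ and $e=-1$.

The sets $Y\cap M_a$ and $M_a\setminus Y$ are open and closed in $M_a$, and the cell is attached to the one that contains $z$. By induction, the counters equal $b_j(Y\cap M_a)$ throughout the scan. At the end they equal $b_j(Y)$. ∎

**Proof of Lemma 3.1.** *Choice of $\kappa$.* Substitute $y=\kappa^it$ in (3.1). This shows that $u(\kappa^i)$ is a polynomial in $\kappa$ of degree $i+i^2+\sum_{i<l<D}l$, with leading coefficient $\pm\int_0^1t^{i-1}(t-1)\,dt\ne0$. These degrees increase strictly with $i$ and are less than $D^2$.

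The difference of two critical values of $h_0$ is therefore a nonzero polynomial in $\kappa$ of degree less than $(m+1)D^2$. At most $\mu^2(m+1)D^2$ integers are unsuitable, and we find a suitable one by trial.

*The form is determined by conjugation.* Number the critical values so that $w_1<\dots<w_\mu$. Write $T_i:=T_i^\prec$ and $J_{ij}:=\langle T_i,T_j\rangle$. The mirror order is the reverse order, and its thimbles are $cT_i$. We reach it by moving $1$ past $2,\dots,\mu$, then $2$ past $3,\dots,\mu$, and so on.

At the start of round $j$, the $j$th thimble already has its final value $cT_j$. The round applies $V\mapsto V+\langle V,cT_j\rangle cT_j$ to all later thimbles. This map preserves the form by Theorem 2.3(ii), so their mutual intersection numbers do not change. Consequently,
$$cT_i=T_i+\sum_{j<i}J_{ij}\,cT_j.$$
Applying $c$ gives $cT_i=T_i+\sum_{j<i}J_{ij}T_j$. Thus $J$ is the sum of the matrix of $c$ and its transpose. It remains to show that this matrix is $C^{\otimes m}$.

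*Reduction to one variable.* Put $\omega:=e^{3\pi\sqrt{-1}/4}$. The parallel rays $w_i+\omega[0,\infty)$ give a path system for $\prec$. Let $\ell_i\subset\mathbb C$ be the curve through $\kappa^i$ that is parametrized by $t\in\mathbb R$ so that $u=u(\kappa^i)+\omega t^2$. On $\ell_{\alpha_1}\times\dots\times\ell_{\alpha_m}$ we have
$$h_0=w_\alpha+\omega\sum_\nu\kappa^{\nu D^2}t_\nu^2.$$
This product is therefore the thimble $T_\alpha$.

Let $b$ exceed all critical values of $u$, and regard the $\ell_i$ as cycles of the pair $(\{\operatorname{Re}u\le b\},\{\operatorname{Re}u\le-b'\})$. For large $b'$, the $m$th power of this pair is contained in $(\mathbb C^m,X_{a_0})$. The cross product commutes with conjugation, so it suffices to prove $c\ell_i=\sum_jC_{ij}\ell_j$.

*One variable.* Let the argument of $\omega$ increase to $\pi$. This does not change the classes $\ell_i$.

For odd $i$, the point $\kappa^i$ is a local minimum of $u|_{\mathbb R}$. The limiting curve leaves it perpendicularly to the real axis and lies in $\{\operatorname{Im}u=0\}$. By the maximum principle, this set contains no closed curve. The limiting curve thus never returns to the real axis and meets no other critical point. It is invariant under conjugation, so $c\ell_i=\ell_i$.

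For even $i$, the point $\kappa^i$ is a local maximum. The limiting curve is the segment $[\kappa^{i-1},\kappa^{i+1}]$, continued by one half of $\ell_{i-1}$ and one half of $\ell_{i+1}$. Conjugation fixes the segment and exchanges the halves. Hence $c\ell_i=\ell_i+\ell_{i-1}+\ell_{i+1}$. ∎

**Proof of Theorem 3.2.** By Lemma 2.2, we can compute $\chi(t,w):=\chi_{h_0+t(f-h_0)}(w)$ and its discriminant $E(t)$. We have $E(0)E(1)\ne0$. The arcs
$$t_\lambda(r):=r+\sqrt{-1}\,\lambda r(1-r),\qquad r\in[0,1],\quad\lambda=0,\dots,\deg E,$$
meet only at their endpoints. One of them therefore avoids the zeros of $E$, and we find it by (S2).

For this $\lambda$, the set $\{(r,w)\in[0,1]\times\mathbb C:\chi(t_\lambda(r),w)=0\}$ lies in $\mathbb R^3$ and is defined in degree $D^{O(m)}$. Its components are the graphs of $\mu$ continuous functions $w_i(r)$. Using (S2), we describe these graphs and all the sets $\{r:\operatorname{Im}w_i(r)<\operatorname{Im}w_j(r)\}$. This yields
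$$0=r_0<\dots<r_N=1,\qquad N\le D^{O(m)},$$
such that the signs of all $\operatorname{Im}(w_i-w_j)$ are constant between consecutive $r_\nu$. We also compare the real parts of the $w_i$ at every $r_\nu$.

For each open interval, choose an order in which $i\prec j$ whenever $\operatorname{Im}w_i<\operatorname{Im}w_j$. By continuity, it is admissible on the closed interval. Now start at $r=0$ with the basis and the form of Lemma 3.1. At each $r_\nu<1$, reorder to the order of the next interval. By Lemma 2.5(iii), nothing changes within the intervals, so we end with the thimbles of $f$.

There are at most $N\mu^2$ updates, all in $\mathbb F_2^\mu$. The real computations form a bounded number of stages, each of cost polynomial in $D^m$. The total cost is thus $D^{O(m)}$. ∎

**Proof of Theorem 4.1.** (i) Order the monomials $\varepsilon^a\delta^b\gamma^e$ of $\Theta$ lexicographically by $(e,b,a)$. All exponents are less than $K$, and on $\Omega$ we have
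$$\frac{\gamma}{\delta^{K-1}\varepsilon^{K-1}}\le\frac{\delta}{\varepsilon^{K-1}}\le\varepsilon.$$
Every other monomial is thus at most $\varepsilon$ times the first one. By the choice of $\varepsilon_0$, the polynomial $\Theta$ has no zero on $\Omega$. In particular, $f$ is simple and $\chi_f(0)\ne0$.

The factor $\delta^2-A\gamma$ does not vanish on $\Omega$ and is positive as $\gamma\to0$, so it is positive throughout. On $\{f\le0\}$ we therefore have $P\le-\gamma h\le A\gamma<\delta^2$. This gives $|y^2-g+\delta|<\delta$, and hence $g>0$. No $g_i$ vanishes on $\{f\le0\}$, so their signs are constant on each component. This proves (i).

(ii) On $\{P=0\}$ we have $g=y^2+\delta>0$. Hence $Z:=Z_{\varepsilon,\delta}$ is open and closed in this algebraic set. Its points satisfy $|x|\le2$ and $|y|\le G$, so $Z$ is compact and $h\le-1$ on $Z$.

On $Y:=Y_{\varepsilon,\delta,\gamma}$ we have $h\le-P/\gamma\le0$. A point of $Y$ with $h=0$ would lie in $Z$, which is impossible. Thus $\varphi:=P/(-h)$ is smooth near $Y$. It is nonnegative, its zero set in $Y$ is $Z$, and
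$$Y\cap\{\varphi\le\gamma'\}=Y_{\varepsilon,\delta,\gamma'},\qquad0<\gamma'\le\gamma.$$
By (i), every such $\gamma'$ is a regular value of $\varphi$. Therefore $Y$ deformation retracts onto each of these sets.

Moreover, a nonnegative continuous semialgebraic function on a compact semialgebraic set has all its sufficiently low sublevel sets deformation retract onto its zero set; see [13]. Together these retractions prove (ii).

(iii) Any two points of $\Omega$ are joined by a piecewise smooth path in $\Omega$. Along it, the sets $\{f\le0\}$ stay in the compact set $\{h\le0\}$, and $0$ stays a regular value. By Ehresmann's theorem they form a trivial family. No $g_i$ vanishes on this family, so the trivialization preserves the subsets $Y$. Their Betti numbers are therefore constant on $\Omega$.

By (ii) and Lemma 2.1, the top degree with nonzero homology is $\dim Z_{\varepsilon,\delta}$, which is consequently constant as well. Now $Z_{\varepsilon,\delta}$ projects onto $S_\varepsilon\cap\{g\ge\delta\}$ with finite fibers, so these two sets have equal dimension. If $S_\varepsilon$ is empty, we are done. Otherwise, choose a point of $S_\varepsilon$ of maximal local dimension. For small $\delta$, a neighborhood of this point lies in $\{g\ge\delta\}$. The constant therefore equals $\dim S_\varepsilon$. ∎

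**Proof of Theorem 5.1.** By (S1), we list the realizable sign vectors that satisfy $\Phi$. The global or local dimension of a finite union is the largest one among its members. It thus suffices to treat the realization $R$ of one sign vector. It has the form
$$R=\{q=0,\ g_1>0,\dots,g_l>0\},$$
where $q$ is the sum of the squares of the vanishing $p_i$, and the $g_j$ are the other $p_i$ with suitable signs.

For the local dimension, translate $x$ to the origin and add the condition $\varepsilon-|x|^2>0$. For the global dimension, let $\iota(x):=x/|x|^2$. Then $R$ is the union of $R\cap B(0,2)$ and $\iota(R')$, where
$$R':=\{x:0<|x|<2,\ \iota(x)\in R\}.$$
The set $R'$ is described by $|x|^2>0$, $4-|x|^2>0$ and the signs of the polynomials $|x|^{2d}p_i(\iota(x))$, which have degree at most $2d$. Since $\iota$ preserves dimension, all cases reduce to Assumption B with $D=O(sd)$ and $m=n+1$.

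By Lemmas 3.1 and 2.2(i), we compute $h$, $\Theta$, $K\le D^{O(m)}$ and $\varepsilon_0$ at cost $D^{O(m)}$. We then form (4.1) at $(\varepsilon_0,\varepsilon_0^K,\varepsilon_0^{K^2})$. For rational input, these parameters and the coefficients of $f$ have bit size $\tau(sd)^{O(n)}$.

Theorem 3.2 supplies the thimbles. By (S2), we find the conjugate pairs of critical values and compare their real parts. Lemma 2.2(ii) gives the indices of the real critical points and decides which of them lie in $Y$. We can therefore run Algorithm 1, and by Theorems 2.7 and 4.1 it returns the desired dimension. There are $(sd)^{O(n)}$ runs, each of cost $(sd)^{O(n)}$.

For an algebraic set, no sign vectors need to be listed. Forming the sums of squares takes $s\,d^{O(n)}$ operations, after which $D=O(d)$.

Finally, for fixed $s,d,n$ and $\Phi$, the algorithm is a finite computation tree with rational constants. Its correctness is a first-order statement about ordered fields. By the Tarski–Seidenberg principle, it holds over every real closed field. ∎

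**Proof of Theorem 5.3.** Call a positive number *moderate* if the absolute value of its logarithm is at most $\tau(sd)^{O(n)}$. We have just seen that $\varepsilon_0$, $\varepsilon_0^K$ and $\varepsilon_0^{K^2}$ are moderate. Part (i) follows from Theorem 4.1(iii) by taking the least $\sqrt{\varepsilon_0}$ over all sign vectors.

For (ii), note that $|\iota(x)-\iota(x')|\ge|x-x'|/4$ on $B(0,2)\setminus\{0\}$. It therefore suffices to consider a $k$-dimensional set $S_\varepsilon$ as in Assumption B with $g_0=4-|x|^2$. We take $Z$ and $Y$ at the parameters above.

The box $Q$ contains the $1$-neighborhood of $Z$. On $Q$ we have $h\le-1$, and $|\nabla P|$ has a moderate bound. Hence there is a moderate $r\le1$ such that $f\le0$ on the open $r$-neighborhood $W$ of $Z$. Since $W$ is a union of balls meeting $Y$, Theorem 4.1(i) gives $Z\subset W\subset Y$. By Lemma 2.1 and Theorem 4.1, the map $H_k(Z)\to H_k(W)$ is nonzero.

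We now use the deformation argument of Federer and Fleming [14]. Let $\eta:=r/m$ and $v\in[0,\eta)^m$, and tile $\mathbb R^m$ by cubes with centers $v+\eta\mathbb Z^m$. Suppose that every $z\in Z$ satisfies $z_\nu\in v_\nu+\eta\mathbb Z$ for fewer than $k$ indices $\nu$.

Project radially from the centers of the faces of dimensions $m,m-1,\dots,k$, in this order. Each projection preserves the stated property, so the next one is defined on the image of $Z$. Every point stays in one closed cube, and hence in $W$. Thus $Z$ is deformed within $W$ into the $(k-1)$-skeleton, which contradicts the nonvanishing of $H_k(Z)\to H_k(W)$.

Consequently, for every $v$ there is a set $I$ of $k$ coordinates with $v_I\in\pi_I(Z)+\eta\mathbb Z^k$, where $\pi_I$ is the coordinate projection. Averaging over $v$, we find an $I$ with
$$\operatorname{vol}_k\pi_I(Z)\ge V:=2^{-m}\eta^k.$$
If $I$ does not contain the coordinate $y$, then $\pi_I(Z)\subset\pi_I(S_\varepsilon)$, and so $\mathcal H^k(S_\varepsilon)\ge V$.

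Otherwise, put $\theta:=V/4^k$. The part of $\pi_I(Z)$ with $|y|\le\theta$ has volume at most $2\theta\,4^{k-1}=V/2$. The rest is covered by the images of $S_\varepsilon\cap\{g-\delta\ge\theta^2\}$ under the two maps
$$x\longmapsto\pi_I\bigl(x,\pm\sqrt{g(x)-\delta}\bigr).$$
On this set both maps have a moderate Lipschitz bound $\Lambda$. Hence $\mathcal H^k(S_\varepsilon)\ge V/(4\Lambda^k)$, which is moderate. ∎
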